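# Harmonic analysis on the infinite-dimensional unitary group for all values of the parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We decompose Olshanski's representations $T_{zw}$ of $U(\infty)\times U(\infty)$ into irreducibles for every $(z,w)\in\mathbb C^2$. This includes the half-space $\Re(z+w)\le-\frac12$, where there is no distinguished spherical vector. The main tool is a closed formula for the spectral measures of the zw-characters. These measures have an explicit density with respect to a product of two z-measures, the spectral measures of the infinite symmetric group.

Borodin and Olshanski showed that a certain image of the spectral measure is a determinantal point process. We prove that passing to this image loses nothing, and we give the inverse map. In particular, we prove their conjecture that the gamma parameters vanish almost surely.

**Contents**

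Introduction
1. Characters, zw-measures and z-measures
2. Factorization of the zw-weights
3. The spectral measure
4. The point process determines the spectral measure
5. The blocks of $T_{zw}$
6. Integral representation on a block
7. The decomposition of $T_{zw}$

## Introduction

### (a) Preface

The group $U(\infty)=\bigcup U(N)$ has no Haar measure. In place of its biregular representation, Olshanski [Ol1] constructed unitary representations $T_{zw}$ of $U(\infty)\times U(\infty)$, one for each $(z,w)\in\mathbb C^2$. He also constructed a related family of characters $\chi_{z,z',w,w'}$. Each of these is the integral of the extreme characters $\chi^\omega$, $\omega\in\Omega$, against a probability measure $P$, called its spectral measure. Borodin and Olshanski [BO2] studied two problems.

**Problem 1.** Find the irreducible decomposition of $T_{zw}$.

**Problem 2.** Find the spectral measure $P$ of $\chi_{z,z',w,w'}$.

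Their main result [BO2, Theorem 10.1] concerns a map $\iota$ from $\Omega$ to point configurations on $\mathbb R\setminus\{\pm\frac12\}$. It says that $\iota_*P$ is a determinantal process with a hypergeometric kernel.

This leaves two gaps. First, $\iota$ is not injective. It forgets the parameters $\gamma^\pm$, drops beta parameters equal to $1$, and mixes the sequences $\beta^+$ and $\beta^-$ [BO2, §9]. Second, $P$ decomposes $T_{zw}$ only when $\Re(z+w)>-\frac12$ and neither $z$ nor $w$ is an integer. We close both gaps.

### (b) A formula for the spectral measure

A point of $\Omega$ is a pair of points of the Thoma cone subject to $\beta_1^++\beta_1^-\le1$. The cone carries the homogeneous extension $\mathfrak M_{z,z'}$ of the z-measure. Up to an integer shift of the parameters, needed only in the degenerate series, we prove that $P$ is carried by $\{\beta_1^++\beta_1^-<1\}$ and equals $C\cdot F\cdot\mathfrak M_{z,z'}\otimes\mathfrak M_{w,w'}$ there (Theorem 3.2). The constant $C$ is a ratio of Barnes functions, and almost everywhere

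$$
F=\prod_i\Big(\frac{1-\beta_i^+}{1+\alpha_i^+}\Big)^{w+w'}\prod_j\Big(\frac{1-\beta_j^-}{1+\alpha_j^-}\Big)^{z+z'}\prod_{i,j}\Big(\frac{(1+\alpha_i^++\alpha_j^-)(1-\beta_i^+-\beta_j^-)}{(1+\alpha_i^+-\beta_j^-)(1-\beta_i^++\alpha_j^-)}\Big)^2. \tag{0.1}
$$

It follows that $\gamma^\pm=0$ almost surely, as conjectured in [BO2, §9]. We then prove a law of large numbers for $\prod_{i\le n}\beta_i^+/\alpha_i^+$, which separates $\beta^+$ from $\beta^-$. Hence $\iota$ is injective on a set of full measure (Theorem 4.3).

### (c) The main result

Formula (0.1) makes sense without any restriction on $z+z'+w+w'$. We show that for all nonintegral $z,w$,

$$
T_{zw}\cong\int^\oplus_{\beta_1^++\beta_1^-<1}T^\omega\,(\mathfrak M_{z,\bar z}\otimes\mathfrak M_{w,\bar w})(d\omega),
$$

where $T^\omega$ is the irreducible spherical representation attached to $\chi^\omega$. When a parameter is an integer, the corresponding factor is replaced by Lebesgue measures on finite-dimensional faces of the cone. Theorem 7.1 gives the full statement, which solves Problem 1 on all of $\mathbb C^2$.

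### (d) Connection with previous work

The study of $T_{zw}$ for $\Re(z+w)\le-\frac12$ was posed as a problem in [Ol1] and again by Gorin [Go]. Gorin proved disjointness of the $T_{zw}$ for nonintegral parameters with $\Re(z+w)>-\frac12$. Corollary 7.2 removes both restrictions.

The splitting into blocks at integer parameters is due to Kerov, Olshanski and Vershik [KOV] for the symmetric group, and to Osinenko [Os] for $U(\infty)$. No novelty is claimed for the integer parameters treated in [Os].

Bufetov [Bu] and Qiu [Q] solved the parallel problems for infinite Pickrell and Hua–Pickrell measures, including the vanishing of the Gaussian parameter. The picture of an infinite spectral measure with finite ergodic components comes from their work. They use infinite determinantal measures, and our method is different.

The z-measures were known to be a degeneration of the zw-measures [BO4]. Formula (0.1) goes in the opposite direction and involves no limit in the parameters. The facts we use about z-measures are due to Borodin and Olshanski [BO1].

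### (e) Organization of the paper

Section 1 collects notation and known results. Sections 2–4 treat Problem 2. Section 5 reduces Problem 1 to an integral representation of harmonic functions that may have infinite mass. Section 6 proves this representation, and Section 7 deduces the decomposition.

## 1. Characters, zw-measures and z-measures

### (a) The Thoma cone

Let $\Theta$ be the set of triples $\theta=(\alpha,\beta,\delta)$, where $\alpha$ and $\beta$ are nonincreasing nonnegative sequences and $\gamma:=\delta-\sum(\alpha_i+\beta_i)\ge0$. In the product topology $\Theta$ is locally compact, and the sets $\{\delta\le R\}$ are compact. The face $\Theta(p,q)$ is given by $\gamma=\alpha_{p+1}=\beta_{q+1}=0$.

Define a measure $\sigma_\theta$ of mass $\delta$ on $[-\beta_1,\alpha_1]$ by

$$\int g\,d\sigma_\theta=\gamma g(0)+\sum_i\int_{-\beta_i}^{\alpha_i}g(s)\,ds.$$

Its moments are continuous in $\theta$, so $\sigma_\theta$ is weakly continuous.

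For a Young diagram $\mu$ with $d$ diagonal boxes, put $a_i=\mu_i-i+\frac12$ and $b_i=\mu_i'-i+\frac12$ for $i\le d$, and $a_i=b_i=0$ for $i>d$. Put $\theta_N(\mu)=(a/N,b/N,|\mu|/N)$. We write $c(\square)$ for the content of a box, $H(\mu)$ for the product of the hook lengths, $(x)_\mu=\prod_\square(x+c(\square))$, and $V(x)=\prod_{i<j}|x_i-x_j|$. The midpoint rule on each diagonal hook gives

$$
\frac1N\sum_{\square\in\mu}g\big(c(\square)/N\big)=\int g\,d\sigma_{\theta_N(\mu)}+O\big(|\mu|N^{-2}\sup|g'|\big), \tag{1.1}
$$

with the supremum over $[-b_1/N,a_1/N]$.

*Vague convergence* on an open set means convergence on continuous functions with compact support in that set.

### (b) Extreme characters

The extreme characters $\chi^\omega$ of $U(\infty)$ are indexed by

$$\Omega=\{\omega=(\theta^+,\theta^-)\in\Theta^2:\ \beta_1^++\beta_1^-\le1\}.$$

Let $\Omega^\circ$ be the subset where the inequality is strict. It is open in $\Theta^2$. Let $T^\omega$ be the irreducible representation of $U(\infty)^2$ with matrix coefficient $\chi^\omega(U_1U_2^{-1})$ [Ol1, §2].

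Let $\mathbb{GT}_N$ be the set of signatures $\lambda=(\lambda_1\ge\dots\ge\lambda_N)\in\mathbb Z^N$. The corresponding $U(N)$-module $V_\lambda$ has character $\chi^\lambda$ and dimension $\operatorname{Dim}\lambda$. We write $\lambda\prec\nu$ for interlacing, and $\operatorname{Dim}(\lambda,\nu)$ for the number of interlacing paths from $\lambda$ to $\nu$. The positive and negative coordinates of $\lambda$ form two diagrams $\lambda^\pm$, and we put $\omega_N(\lambda)=(\theta_N(\lambda^+),\theta_N(\lambda^-))$.

We use two known facts.

**(A)** [BO2, Theorem 2.2]. Let $\chi$ be a character of $U(\infty)$ with $\chi|_{U(N)}=\sum P_N(\lambda)\chi^\lambda/\operatorname{Dim}\lambda$. Then the images of $P_N$ under $\omega_N$ converge weakly to the spectral measure of $\chi$.

**(B)** [BO3, §§2–3]. Write $\chi^\omega|_{U(N)}=\sum\varphi_\omega(\lambda)\chi^\lambda$. Then $\varphi_\omega(\lambda)$ is nonnegative and continuous in $\omega$, and $\varphi_\omega(\lambda)=\sum_{\nu\succ\lambda}\varphi_\omega(\nu)$. For fixed $\lambda$,

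$$\lim_{M\to\infty}\ \sup_{\nu\in\mathbb{GT}_M}\Big|\frac{\operatorname{Dim}(\lambda,\nu)}{\operatorname{Dim}\nu}-\varphi_{\omega_M(\nu)}(\lambda)\Big|=0 .$$

### (c) The shift

Merge the beta parameters into one sequence:

$$y_j=\beta_j^+\quad(j\ge1),\qquad y_j=1-\beta^-_{1-j}\quad(j\le0).$$

It is nonincreasing, tends to $1$ at $-\infty$, and tends to $0$ at $+\infty$. Let $\tau$ keep $\alpha^\pm,\gamma^\pm$ fixed and satisfy $y_j(\tau\omega)=y_{j-1}(\omega)$. It is a homeomorphism of $\Omega$, and $\chi^{\tau\omega}=\chi^\omega\det$ [BO3, §2]. Since $\Omega^\circ=\{y_0>y_1\}$,

$$\Omega=\bigcup_{k\in\mathbb Z}\tau^{-k}\Omega^\circ. \tag{1.2}$$

Write $\lambda+k$ for $(\lambda_1+k,\dots,\lambda_N+k)$. For fixed $j$ we have $y_j(\omega_N(\lambda))=\#\{i:\lambda_i\ge j\}/N+O(1/N)$. It follows that each coordinate of $\omega_N(\lambda+k)$ differs from that of $\tau^k\omega_N(\lambda)$ by $O(1/N)$, uniformly in $\lambda$.

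### (d) The zw-measures

A pair $(z,z')$ is *nondegenerate* if $z'=\bar z\notin\mathbb Z$, or if $z,z'$ lie in a common interval $(k,k+1)$ with $k\in\mathbb Z$. Its *order* is then $q=+\infty$. A pair is *degenerate of order* $q\in\mathbb Z$ if one entry equals $q$ and the other is real and exceeds $q-1$.

Put $\Sigma=z+z'+w+w'$. A quadruple is *admissible* if $(z,z')$ and $(w,w')$ are such pairs, of orders $q$ and $\tilde q$, with $q+\tilde q\ge0$ and $\Sigma>-1$. The character $\chi_{z,z',w,w'}$ is then defined by $P_N=P_N'/(s_1\cdots s_N)$, where

$$
P_N'(\lambda)=\prod_{i=1}^N\frac{1}{\Gamma(z-\lambda_i+i)\Gamma(z'-\lambda_i+i)\Gamma(w+N+1+\lambda_i-i)\Gamma(w'+N+1+\lambda_i-i)}\cdot\operatorname{Dim}^2\lambda,
$$

$$
s_i=\frac{\Gamma(\Sigma+i)}{\Gamma(z+w+i)\Gamma(z+w'+i)\Gamma(z'+w+i)\Gamma(z'+w'+i)\Gamma(i)} .
$$

The support of $P_N$ is $\{q\ge\lambda_1,\ \lambda_N\ge-\tilde q\}$; see [BO2, §3]. If $P$ is the spectral measure, then $\tau_*^kP$ is the spectral measure for $(z+k,z'+k,w-k,w'-k)$.

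### (e) The z-measures

Put $t=zz'$ and

$$m_{z,z'}(\mu)=(-z)_\mu(-z')_\mu/H(\mu)^2 .$$

Then $\sum_{|\mu|=n}m_{z,z'}(\mu)=(t)_n/n!$. For a nondegenerate pair, set

$$
r=r(z,z')=\sum_{k\in\mathbb Z}\frac1{(k-z)(k-z')}=\pi\,\frac{\cot\pi z'-\cot\pi z}{z-z'}>0,
$$

the last expression being understood by continuity at $z=z'$. We need a third known fact.

**(C)** Let $(z,z')$ be nondegenerate. The images under $\theta_n$ of the normalized weights $m_{z,z'}$ on $\{|\mu|=n\}$ converge weakly to a probability measure on $\{\delta=1\}$ [KOO]. This is the z-measure with parameters $(-z,-z')$. Almost surely for this measure, $\gamma=0$, the $\alpha_i$ are distinct, the $\beta_i$ are distinct, and

$$\lim_{n\to\infty}\tfrac1n\log\alpha_n=\lim_{n\to\infty}\tfrac1n\log\beta_n=-r \tag{1.3}$$

[BO1, Theorems I, III, V].

Let $\mathfrak M_{z,z'}$ be the measure on $\Theta$ under which $\delta$ has density $\delta^{t-1}/\Gamma(t)$ and $\theta/\delta$ is independent of $\delta$, with the z-measure as its law. Thus

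$$\mathfrak M_{z,z'}(\delta\le x)=x^t/\Gamma(t+1). \tag{1.4}$$

For a degenerate pair of order $q\ge1$, let $\mathfrak M_{z,z'}$ be the multiple of $V(\beta)^2\prod\beta_j^{z+z'-2q}\,d\beta$ on $\Theta(0,q)$ that satisfies (1.4). For $q=0$, let it be the unit mass at the origin.

**Lemma 1.1.** *For a pair of order $q\ge0$, the images of $N^{-t}m_{z,z'}$ under $\theta_N$ converge vaguely on $\Theta$ to $\mathfrak M_{z,z'}$.*

*Proof.* In the nondegenerate case, group the diagrams by $n=|\mu|$. We have $\theta_N(\mu)=(n/N)\theta_n(\mu)$ and $(t)_n/n!\sim n^{t-1}/\Gamma(t)$. By (C) we obtain a Riemann sum for $\mathfrak M_{z,z'}$, in which the terms with $n\le\varepsilon N$ contribute $O(\varepsilon^t)$.

In the degenerate case, $m_{z,z'}$ lives on diagrams with at most $q$ columns. With $x_j=\mu'_j+q-j$, it is proportional to $V(x)^2\prod\Gamma(x_j+z+z'-2q+1)/x_j!$. This again gives a Riemann sum. ∎

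## 2. Factorization of the zw-weights

**Proposition 2.1.** *For $\lambda\in\mathbb{GT}_N$, the following identity of meromorphic functions of the parameters holds:*

$$P_N'(\lambda)=P'_N(0)\,m_{z,z'}(\lambda^+)\,m_{w,w'}(\lambda^-)\,F_N(\lambda).$$

*Here*

$$
F_N=\frac{(N)_{\lambda^+}^2}{(N+w)_{\lambda^+}(N+w')_{\lambda^+}}\cdot\frac{(N)_{\lambda^-}^2}{(N+z)_{\lambda^-}(N+z')_{\lambda^-}}\cdot X_N^2,
$$

$$
X_N=\prod_{i,j}\frac{(N+a_i^++a_j^-)(N-b_i^+-b_j^-)}{(N+a_i^+-b_j^-)(N-b_i^++a_j^-)} .
$$

*Proof.* Compare the configuration $\{\lambda_i+\frac{N+1}2-i\}$ with the configuration $I$ of the zero signature. It has points $A=\{\pm(\frac N2+a_i^\pm)\}$ outside $I$ and holes $D=\{\pm(\frac N2-b_i^\pm)\}$ inside $I$ [BO2, Proposition 4.1]. Put $v(x)=\prod_{x'\in I\setminus\{x\}}|x-x'|$. As in the proof of [BO2, Proposition 5.7], Weyl's formula becomes

$$\operatorname{Dim}\lambda=\frac{V(A)V(D)}{\prod_{x\in A,\,x'\in D}|x-x'|}\cdot\frac{\prod_{x\in A}v(x)}{\prod_{x\in D}v(x)} .$$

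Apply this also to the two signatures obtained by keeping only $\lambda^+$ or only $\lambda^-$, and divide. Only the factors linking a plus point with a minus point survive. By the hook-content formula,

$$\operatorname{Dim}\lambda=\frac{(N)_{\lambda^+}}{H(\lambda^+)}\cdot\frac{(N)_{\lambda^-}}{H(\lambda^-)}\cdot X_N .$$

It remains to treat the gamma factors. Adding a box of content $c$ to $\lambda^+$ multiplies their product by $\frac{(c-z)(c-z')}{(N+w+c)(N+w'+c)}$. Adding a box to $\lambda^-$ gives the same factor with $(z,z')$ and $(w,w')$ interchanged. ∎

Define a continuous function on $\Omega^\circ$ by

$$
F(\omega)=\exp\Big(-(w+w')\!\int\!\frac{\sigma_{\theta^+}(ds)}{1+s}-(z+z')\!\int\!\frac{\sigma_{\theta^-}(ds)}{1+s}-2\!\iint\!\frac{\sigma_{\theta^+}(ds)\,\sigma_{\theta^-}(ds')}{(1+s+s')^2}\Big).
$$

When $\gamma^\pm=0$, this is (0.1).

**Proposition 2.2.** *Let $K\subset\Omega^\circ$ be compact. For large $N$, every pair of diagrams with $(\theta_N(\lambda^+),\theta_N(\lambda^-))\in K$ forms a signature of length $N$. Uniformly over these pairs,*

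$$F_N(\lambda)=F(\omega_N(\lambda))\,(1+O(1/N)).$$

*Proof.* On $K$ we have $\beta_1^++\beta_1^-\le1-\varepsilon$ for some $\varepsilon>0$. So the two diagrams together have at most $(1-\varepsilon)N+1$ rows, and $N+c\ge\varepsilon N$ for all their boxes. Also $|\lambda^\pm|=O(N)$. Hence

$$\log\frac{(N+w)_{\lambda^+}}{(N)_{\lambda^+}}=w\sum_{\square\in\lambda^+}\frac1{N+c(\square)}+O(1/N),$$

and (1.1) applies. The other three ratios are treated in the same way. Finally, $\log X_N$ equals minus the double integral exactly, because $\partial_s\partial_{s'}\log(1+s+s')=-(1+s+s')^{-2}$. ∎

Let $G$ be the Barnes function. We have

$$\prod_{i=1}^N\frac{\Gamma(a+i)}{\Gamma(i)}\sim\frac{(2\pi)^{a/2}e^{-aN}N^{aN+a^2/2}}{G(1+a)} .$$

In $P_N'(0)/(s_1\cdots s_N)$, the numerator has $a=z+w,\ z+w',\ z'+w,\ z'+w',\ 0$, and the denominator has $a=z,z',w,w',\Sigma$. The two lists have the same sum. Their sums of squares differ by $-2zz'-2ww'$. Therefore

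$$\frac{P_N'(0)}{s_1\cdots s_N}\sim C\,N^{-zz'-ww'}, \tag{2.1}$$

where

$$C=\frac{G(1+z)G(1+z')G(1+w)G(1+w')G(1+\Sigma)}{G(1+z+w)G(1+z+w')G(1+z'+w)G(1+z'+w')} .$$

For exceptional parameters, finitely many gamma factors may be infinite. If finitely many factors, including all of these, are replaced by nonzero constants, then (2.1) still holds with some nonzero constant.

## 3. The spectral measure

Let $q,\tilde q\in\mathbb Z\cup\{+\infty\}$ with $q+\tilde q\ge0$. We say that $\omega$ has *type* $(q,\tilde q)$ if

- $y_j=1$ for $j\le-\tilde q$;
- $y_j=0$ for $j>q$;
- $y_j>y_{j+1}$ for $-\tilde q\le j\le q$.

For $q,\tilde q\ge0$, this means that $\omega\in\Omega^\circ$ and that $\beta^+$ and $\beta^-$ have exactly $q$ and $\tilde q$ nonzero terms, distinct within each sequence.

**Lemma 3.1.** *Let $Q$ be a measure on $\Omega$. Suppose that for every $k\in\mathbb Z$ the restriction of $\tau_*^kQ$ to $\Omega^\circ$ is carried by points of type $(q+k,\tilde q-k)$. Then $Q$ is carried by points of type $(q,\tilde q)$.*

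*Proof.* The map $\tau^k$ takes type $(q,\tilde q)$ bijectively onto type $(q+k,\tilde q-k)$. Now use (1.2). ∎

**Theorem 3.2.** *Let $(z,z',w,w')$ be admissible, with orders $q,\tilde q\ge0$. Then $P(\Omega^\circ)=1$, and on $\Omega^\circ$*

$$P=C\cdot F\cdot\mathfrak M_{z,z'}\otimes\mathfrak M_{w,w'}.$$

*For an arbitrary admissible quadruple, this applies to $\tau_*^kP$ for any integer $k$ with $-q\le k\le\tilde q$.*

*Proof.* By Propositions 2.1 and 2.2, formula (2.1) and Lemma 1.1, the images of $P_N$ converge vaguely on $\Omega^\circ$ to the right-hand side. By (A), the formula holds on $\Omega^\circ$. In particular, $P|_{\Omega^\circ}$ is carried by points of type $(q,\tilde q)$.

The same argument applies to $\tau_*^kP$ whenever $q+k\ge0$ and $\tilde q-k\ge0$. If $q+k<0$, all coordinates of the shifted signatures are negative. Then $\beta_1^-=1$ in the limit, and $\tau_*^kP(\Omega^\circ)=0$. The case $\tilde q-k<0$ is symmetric.

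By Lemma 3.1, $P$ is carried by points of type $(q,\tilde q)$, and these lie in $\Omega^\circ$. ∎

**Corollary 3.3.** *For every admissible quadruple, almost every $\omega$ has type $(q,\tilde q)$ and $\gamma^+=\gamma^-=0$. Thus $\beta^+$ contains exactly $\max(-\tilde q,0)$ ones and $\beta^-$ contains exactly $\max(-q,0)$ ones.*

*Proof.* Use Theorem 3.2, fact (C), and the invariance of $\gamma^\pm$ under $\tau$. ∎

## 4. The point process determines the spectral measure

### (a) Removing diagonal hooks

Let $(z,z')$ be nondegenerate, and write $\mathfrak M=\mathfrak M_{z,z'}$. Put

$$
\zeta=\frac{\sin\pi z\,\sin\pi z'}{\pi^2}>0,\qquad \Lambda_n=\sum_{i\le n}\log\frac{\beta_i}{\alpha_i},\qquad \Delta_n={\det}^2\Big[\frac1{\alpha_i+\beta_j}\Big]_{i,j=1}^n .
$$

We split $\theta$ into its *head* $(\alpha_1,\dots,\alpha_n;\beta_1,\dots,\beta_n)$ and its *tail* $\theta'=(\alpha',\beta',\delta')\in\Theta$. The tail is obtained by deleting the head and subtracting its sum from $\delta$.

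**Proposition 4.1.** *On the open set $W_n=\{\alpha_1>\dots>\alpha_{n+1},\ \beta_1>\dots>\beta_{n+1}\}$, which has full measure,*

$$\mathfrak M(d\theta)=\zeta^ne^{(z+z')\Lambda_n}\,\Delta_n\,Y_n\prod_{i\le n}d\alpha_i\,d\beta_i\ \mathfrak M(d\theta'),$$

*where*

$$Y_n=\exp\Big(-2\sum_{i\le n}\int\Big(\frac1{\alpha_i-s}+\frac1{\beta_i+s}\Big)\sigma_{\theta'}(ds)\Big).$$

*Proof.* The Frobenius formula for $1/H(\mu)$ and the reflection formula for $\Gamma$ give

$$
m_{z,z'}(\mu)=\zeta^d\prod_{i=1}^d\frac{\Gamma(a_i+\frac12-z)\Gamma(a_i+\frac12-z')\Gamma(b_i+\frac12+z)\Gamma(b_i+\frac12+z')}{\Gamma(a_i+\frac12)^2\,\Gamma(b_i+\frac12)^2}\ {\det}^2\Big[\frac1{a_i+b_j}\Big].
$$

By Cauchy's formula, the squared determinant is the product of those for the head and for the tail, multiplied by

$$\prod_{i\le n<j}\Big(\frac{(a_i-a_j)(b_i-b_j)}{(a_i+b_j)(b_i+a_j)}\Big)^2=Y_n(\theta_N(\mu)).$$

The function $Y_n$ is continuous on $W_n$. On compact subsets of $W_n$, the $i$th gamma ratio is uniformly asymptotic to $(b_i/a_i)^{z+z'}$ for $i\le n$. The head contributes $N^{-2n}\Delta_n$, so summation over heads is a Riemann sum. Now apply Lemma 1.1 to the whole diagram and to its tail. ∎

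We always have $Y_n\le1$. If $\delta'\le\frac12\min(\alpha_n,\beta_n)$, then also

$$Y_n\ge\exp\big(-8n\delta'/\min(\alpha_n,\beta_n)\big). \tag{4.1}$$

### (b) A law of large numbers

Put

$$\kappa=\kappa(z,z')=\tfrac12\big(r(z+z')-\pi\cot\pi z-\pi\cot\pi z'\big).$$

**Proposition 4.2.** *We have $\Lambda_n/n\to\kappa$ almost everywhere with respect to $\mathfrak M$.*

*Proof.* Take a small real $u\neq0$. We mark with a subscript $u$ the quantities belonging to the nondegenerate pair $(z+u,z'+u)$. Put

$$D_u=r(t_u-t)-\log(\zeta_u/\zeta)=2u\kappa+O(u^2).$$

Fix $D>D_u$ and $\varepsilon>0$. Let $E_n$ be the set of strictly decreasing heads with sum at most $1$ such that

$$\min(\alpha_n,\beta_n)\ge e^{-n(r+\varepsilon)},\qquad 2u\Lambda_n\ge Dn.$$

Put $J_n=\int_{E_n}e^{(z+z')\Lambda_n}\Delta_n\,d\alpha\,d\beta$. Proposition 4.1, the bound $Y_n\le1$ and (1.4) give

$$\mathfrak M\big(\text{head}\in E_n,\ \delta'\le e^{-n(r-\varepsilon)}\big)\le\text{const}\cdot\zeta^nJ_n\,e^{-n(r-\varepsilon)t}. \tag{4.2}$$

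Now apply Proposition 4.1 to $\mathfrak M_u$, with heads in $E_n$ and tails satisfying $\delta'\le e^{-n(r+2\varepsilon)}$. For large $n$, all these points lie in $W_n\cap\{\delta\le2\}$, and $Y_n\ge\frac12$ there by (4.1). Hence

$$\infty>\mathfrak M_u(\delta\le2)\ge\text{const}\cdot\zeta_u^n\,e^{Dn}J_n\,e^{-n(r+2\varepsilon)t_u}.$$

So the left-hand side of (4.2) is $O\big(e^{n(D_u-D+\varepsilon(t+2t_u))}\big)$. For small $\varepsilon$ this is summable.

By (C), for almost every $\theta$ with $\delta\le1$, the conditions on $\min(\alpha_n,\beta_n)$ and on $\delta'$ in (4.2) hold for all large $n$. The Borel–Cantelli lemma then gives $\limsup2u\Lambda_n/n\le D_u$ almost everywhere on $\{\delta\le1\}$. Since $\Lambda_n$ is invariant under dilations, this holds almost everywhere on $\Theta$. Divide by $2u$ and let $u\to0$ along sequences of both signs. ∎

### (c) The inverse map

The configuration $\iota(\omega)$ of [BO2, (9.1)] consists of the points $\frac12+\alpha_i^+$, $-\frac12-\alpha_i^-$ and $\frac12-y_j$, with the points $\pm\frac12$ omitted.

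Let $\Omega_{z,z'}$ be the set of points $\omega$ with $\gamma^\pm=0$ that satisfy the following condition.

- If $(z,z')$ is degenerate of order $q$, then $y_q>0=y_{q+1}$.
- If $(z,z')$ is nondegenerate, then $\theta^+$ satisfies (1.3), and

$$\lim_{n\to\infty}\frac1n\sum_{i=1}^n\log\frac{\beta_i^+}{\alpha_i^+}=\kappa(z,z'). \tag{4.3}$$

**Theorem 4.3.** *For every admissible quadruple, $P(\Omega_{z,z'})=1$ and $\iota$ is injective on $\Omega_{z,z'}$. Thus $P$ is the image of the hypergeometric process of* [BO2, Theorem 10.1] *under the inverse of $\iota|_{\Omega_{z,z'}}$.*

*Proof.* Suppose that $\theta^+$ satisfies (1.3). Passing from $\omega$ to $\tau^k\omega$ preserves (1.3) and adds $kr$ to the limit in (4.3). Also $\kappa(z+k,z'+k)=\kappa(z,z')+kr$. So $\tau^k\Omega_{z,z'}=\Omega_{z+k,z'+k}$. This equality holds in the degenerate case as well, and in both cases these sets are pairwise disjoint.

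The first claim now follows from Theorem 3.2, Corollary 3.3 and Proposition 4.2.

A configuration determines $\alpha^\pm$, and it determines $(y_j)$ up to a translation of the index. So two points of $\Omega_{z,z'}$ with the same configuration differ by some $\tau^k$. By disjointness, $k=0$. ∎

## 5. The blocks of $T_{zw}$

From now on $z,w\in\mathbb C$ are arbitrary, $z'=\bar z$ and $w'=\bar w$. Fix $N_0\ge1$ with $N_0+\Sigma>0$.

### (a) The representations

We recall the construction of [Ol1, §3]. The group $U(N)^2$ acts on $L^2(U(N))$ by $f(U)\mapsto f(U_2^{-1}UU_1)$. For $N>N_0$ put

$$
g_N(U)=(1+U_{NN})^z(1+\overline{U_{NN}})^w,\qquad \operatorname{pr}_N(U)=\Big[U_{ij}-\frac{U_{iN}U_{Nj}}{1+U_{NN}}\Big]_{i,j<N},
$$

and $L_Nf=g_N\cdot(f\circ\operatorname{pr}_N)$. Then $L_N/\|g_N\|$ is a $U(N-1)^2$-equivariant isometry from $L^2(U(N-1))$ to $L^2(U(N))$. The inductive limit is $T_{zw}$.

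For $\Re(z+w)>-\frac12$, the functions $f_N=\det(1+U)^z\det(1+\bar U)^w$ satisfy $L_Nf_{N-1}=f_N$. By [Ol1, §6],

$$f_N=\prod_{i=1}^N\Gamma(z+w+i)\Gamma(i)\cdot\sum_\lambda\psi(\lambda)\chi^\lambda, \tag{5.1}$$

where

$$\psi(\lambda)=\frac{\operatorname{Dim}\lambda}{\prod_i\Gamma(z-\lambda_i+i)\Gamma(w+N+1+\lambda_i-i)} .$$

Comparing norms gives

$$\|g_N\|^2=|\Gamma(z+w+N)\Gamma(N)|^2s_N. \tag{5.2}$$

By real analyticity, (5.2) holds whenever $N+\Sigma>0$.

### (b) Representations attached to harmonic functions

The group $U(N)^2$ acts on $\operatorname{End}V_\lambda$ by left and right multiplication. For $\lambda\prec\nu$, extension by zero defines a map $j_{\lambda\nu}:\operatorname{End}V_\lambda\to\operatorname{End}V_\nu$. Branching is multiplicity free, so every equivariant map between such spaces at adjacent levels is a multiple of $j_{\lambda\nu}$, or is zero if $\lambda\nprec\nu$.

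Let $B$ be a set of signatures, and put $B_N=B\cap\mathbb{GT}_N$. Let $\varphi\ge0$ be a function on $B$ with

$$\varphi(\lambda)=\sum_{\nu\in B,\ \nu\succ\lambda}\varphi(\nu). \tag{5.3}$$

Give $\bigoplus_{\lambda\in B_N}\operatorname{End}V_\lambda$ the squared norm $\sum\varphi(\lambda)\operatorname{tr}A_\lambda A_\lambda^*$, discard the null vectors, and complete. The maps $A\mapsto(j_{\lambda\nu}A)_\nu$ are isometric embeddings. Denote the limit representation by $T(B,\varphi)$.

For example, $T(\mathbb{GT},\varphi_\omega)=T^\omega$. Indeed, the identity operators form a cyclic vector $\xi^\omega$ with the required matrix coefficient.

### (c) The blocks

For $\lambda\in\mathbb{GT}_N$, define

$$p(\lambda)=\#\{i:\lambda_i-i\ge z\}\ \text{ if }z\in\mathbb Z,\qquad \tilde p(\lambda)=\#\{i:-\lambda_{N+1-i}-i\ge w\}\ \text{ if }w\in\mathbb Z.$$

For a nonintegral parameter, set the corresponding number equal to $0$. These numbers count the poles of the two groups of gamma factors in $\psi(\lambda)$. They do not decrease along edges $\lambda\prec\nu$.

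A *block* $B$ is a nonempty level set of $(p,\tilde p)$ in $\bigcup_{N\ge N_0}\mathbb{GT}_N$. A path with both ends in $B$ lies entirely in $B$. Put $q=p+z$ if $z\in\mathbb Z$, and $q=+\infty$ otherwise. Define $\tilde q$ in the same way from $\tilde p$ and $w$. For $z\in\mathbb Z$, the condition $p(\lambda)=p$ reads $\lambda_p\ge q\ge\lambda_{p+1}$, with $\lambda_0=+\infty$.

Let $\psi^*$ be obtained from $\psi$ by replacing each infinite gamma factor by its residue. Define a strictly positive function by

$$\varphi(\lambda)=\frac{|\psi^*(\lambda)|^2}{s_{N_0+1}\cdots s_N\,\operatorname{Dim}\lambda},\qquad\lambda\in\mathbb{GT}_N .$$

**Proposition 5.1.** *On each block, $\varphi$ satisfies* (5.3), *and $T_{zw}\cong\bigoplus_BT(B,\varphi)$.*

*Proof.* For $A\in\operatorname{End}V_\lambda$, let $f_A(U)$ be the trace of $AU$ on $V_\lambda$. Then $\|f_A\|^2=\operatorname{tr}AA^*/\operatorname{Dim}\lambda$. By equivariance,

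$$L_Nf_A=\sum_{\nu\succ\lambda}\ell(\lambda,\nu)f_{j_{\lambda\nu}A}\qquad(\lambda\in\mathbb{GT}_{N-1}).$$

The coefficients $\ell(\lambda,\nu)$ are holomorphic in $(z,w)$ on the half-space $N+\Sigma>0$. Formula (5.1) gives

$$\ell(\lambda,\nu)\,\psi(\lambda)=\Gamma(z+w+N)\Gamma(N)\,\psi(\nu),$$

first for $\Re(z+w)>-\frac12$ and then on the whole half-space.

Replace $(z,w)$ by $(z+\varepsilon,w+\tilde\varepsilon)$ and let $\varepsilon,\tilde\varepsilon\to0$. Then $\psi(\lambda)\sim\varepsilon^{p(\lambda)}\tilde\varepsilon^{\tilde p(\lambda)}\psi^*(\lambda)$. Hence $\ell(\lambda,\nu)=0$ unless $\lambda$ and $\nu$ lie in the same block, and in that case

$$\ell(\lambda,\nu)/\|g_N\|=u_N\,\psi^*(\nu)/\psi^*(\lambda).$$

Here $u_N=\Gamma(z+w+N)\Gamma(N)/\|g_N\|$, so $|u_N|^2=1/s_N$ by (5.2).

For $\lambda\in\mathbb{GT}_N$, the map $A\mapsto u_{N_0+1}\cdots u_N\psi^*(\lambda)f_A$ therefore identifies the norms and embeddings of (b) with those of (a). Relation (5.3) expresses the fact that $L_N/\|g_N\|$ is an isometry. ∎

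By (5.3), a block meets all sufficiently high levels. Reading off the defining inequalities at such a level shows that a block with given $(p,\tilde p)$ exists exactly when $q+\tilde q\ge0$.

Replacing $(z,w)$ by $(z+k,w-k)$ translates $B$ and $\varphi$ by $k$. It preserves $(p,\tilde p)$ and replaces $(q,\tilde q)$ by $(q+k,\tilde q-k)$.

## 6. Integral representation on a block

Fix a block $B$. If $z\notin\mathbb Z$, put $\mathfrak N=\mathfrak M_{z,\bar z}$. If $z\in\mathbb Z$ and $q\ge0$, put

$$\mathfrak N=\frac{V(\alpha)^2V(\beta)^2}{\prod_{i\le p,\,j\le q}(\alpha_i+\beta_j)^2}\,d\alpha\,d\beta\quad\text{on }\Theta(p,q).$$

Define $\tilde{\mathfrak N}$ in the same way from $w,\tilde p,\tilde q$.

**Theorem 6.1.** *Let $q,\tilde q\ge0$. There is a constant $C_B>0$ such that the measure $\mathbb M_B=C_B\,F\cdot\mathfrak N\otimes\tilde{\mathfrak N}$ on $\Omega^\circ$ satisfies*

$$\varphi(\lambda)=\int\varphi_\omega(\lambda)\,\mathbb M_B(d\omega),\qquad\lambda\in B. \tag{6.1}$$

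The measure $\mathbb M_B$ may be infinite, both at infinity and near the boundary of a face, so (A) does not apply. We prove (6.1) after three lemmas.

Fix $\lambda\in B_N$, and put $Q_M(\nu)=\operatorname{Dim}(\lambda,\nu)\varphi(\nu)$ for $\nu\in B_M$. By (5.3), $Q_M$ has mass $\varphi(\lambda)$. We identify $Q_M$ with its image under $\omega_M$.

We use the FKG inequality [FKG] in the following form. For the uniform measure on a finite distributive lattice, conditioning on an increasing event does not raise the probability of a decreasing event.

### (a) No mass escapes to infinity

**Lemma 6.2.** *For every block, the family $\{Q_M\}$ is tight on $\Omega$.*

*Proof.* The measure $Q_M/\varphi(\lambda)$ is the law at time $M$ of the Markov chain $\lambda=\nu^{(N)}\prec\nu^{(N+1)}\prec\cdots$ in $B$ with transition probabilities $\varphi(\nu')/\varphi(\nu)$. Given $\nu^{(M)}$, the path from $\lambda$ to $\nu^{(M)}$ is uniformly distributed.

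*Step 1: the extreme coordinates.* Condition on all entries of the path up to level $M$ except $x_k=\nu_1^{(k)}$, $N<k<M$. Then $x$ is uniform on the lattice of sequences

$$\lambda_1\le x_{N+1}\le\dots\le x_{M-1}\le\nu_1^{(M)},$$

conditioned on the increasing event $\{x_k\ge\nu_2^{(k+1)}\text{ for all }k\}$.

Without this last condition, the increments form a uniform composition of $n=\nu_1^{(M)}-\lambda_1$ into $M-N$ nonnegative parts. The first part takes any given value with probability at most $(M-N-1)/(n+M-N-1)\le M/n$. By FKG, for a positive integer $R$, the conditional probability of $x_{N+1}-\lambda_1<R$ is at most $RM/n$. Therefore

$$\operatorname{Prob}\big(\nu_1^{(M)}-\lambda_1\ge2RM\big)\le2\operatorname{Prob}\big(\nu_1^{(N+1)}-\lambda_1\ge R\big).$$

The right-hand side does not depend on $M$ and tends to $0$ as $R\to\infty$. So $\nu_1^{(M)}/M$ is tight. By symmetry, so is $\nu_M^{(M)}/M$.

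*Step 2: the sizes.* For $\nu\in B_{N+n}$, let $\chi^{\nu/\lambda}$ be the character of $U(n)$ on $\operatorname{Hom}_{U(N)}(V_\lambda,V_\nu)$. By the branching rule and (5.3), the functions

$$\varphi(\lambda)^{-1}\sum_{\nu\in B_{N+n}}\varphi(\nu)\,\chi^{\nu/\lambda},\qquad n=1,2,\dots,$$

are compatible with restriction. They are central, positive definite, continuous and normalized, so they define a character of $U(\infty)$.

Given $\nu=\nu^{(N+n)}$, choose an irreducible constituent $\eta\in\mathbb{GT}_n$ of $\chi^{\nu/\lambda}$, with probability proportional to the dimension of its isotypic component. By (A), the variables $|\eta^\pm|/n$ are tight. Since $V_\eta$ occurs in $V_\nu|_{U(n)}$, we have $\nu_i\ge\eta_i\ge\nu_{i+N}$. Hence

$$|\nu^\pm|\le|\eta^\pm|+N\max(|\nu_1|,|\nu_{N+n}|).$$

With Step 1, this shows that $\delta^\pm$ are tight. ∎

### (b) No mass reaches the boundary of a face

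**Lemma 6.3.** *Let $\nu\in\mathbb{GT}_M$. Suppose that $\nu^+$ contains the box $(p,q)$, with hook length $l$, and does not contain $(p+1,q+1)$. For a uniform path from level $1$ to $\nu$, the probability that $(p,q)\in(\nu^{(N)})^+$ is at most $Nl/M$.*

*Proof.* Label each box of $\nu^\pm$ by the first level at which it appears. Paths then correspond to pairs of semistandard tableaux with entries at most $M$, subject to one condition: for every $k$, the two first columns together contain at most $k$ entries $\le k$.

Condition on all entries outside the hook of $(p,q)$. No box outside this hook lies directly below or to the right of a box of the hook. So the conditioning imposes an increasing event on the lattice of semistandard fillings of the hook with entries at most $M$.

By FKG, it suffices to bound the probability that the corner entry is at most $N$ for an unconstrained uniform filling. This is at most the expected number of entries $\le N$. By the symmetry of Schur polynomials, that expectation equals $Nl/M$. ∎

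If $z\in\mathbb Z$ and $p,q\ge1$, put $h^+(\omega)=\alpha_p^++\beta_q^+$, and let $Mh_M^+(\nu)$ be the hook length of $(p,q)$ in $\nu^+$. Otherwise put $h^+=h_M^+=1$. Define $h^-$ and $h_M^-$ symmetrically. Put $h=h^+h^-$ and $h_M=h_M^+h_M^-$.

On compact sets, $h_M(\nu)=h(\omega_M(\nu))+O(1/M)$. Lemma 6.3 and its mirror image give, for $\nu\in B_M$,

$$\operatorname{Dim}(\lambda,\nu)/\operatorname{Dim}\nu\le N\min(h_M^+,h_M^-)\le N\,h_M(\nu)^{1/2}. \tag{6.2}$$

### (c) The local limit

**Lemma 6.4.** *Let $q,\tilde q\ge0$. For a suitable $C_B>0$, the images of the weights $\varphi(\nu)\operatorname{Dim}\nu$ on $B_M$ converge vaguely on $\Omega^\circ\cap\{h>0\}$ to $\mathbb M_B$. Moreover, for every compact $K\subset\Omega^\circ$,*

$$\limsup_{M\to\infty}\sum_{\nu\in B_M,\ \omega_M(\nu)\in K}h_M(\nu)^{1/4}\,\varphi(\nu)\operatorname{Dim}\nu<\infty. \tag{6.3}$$

*Proof.* Let $m_z^*$ be $m_{z,\bar z}$ with its vanishing factors omitted. If $z$ or $w$ is an integer, compare leading coefficients in Proposition 2.1 as the parameters approach their values. Together with Proposition 2.2 and the remark after (2.1), this gives, uniformly on $K$,

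$$\varphi(\nu)\operatorname{Dim}\nu\sim\text{const}\cdot F(\omega_M(\nu))\cdot M^{-|z|^2}m_z^*(\nu^+)\cdot M^{-|w|^2}m_w^*(\nu^-).$$

On $K$ and for large $M$, membership in $B$ imposes separate conditions on $\nu^+$ and $\nu^-$. So we can treat the two factors separately. If $z\notin\mathbb Z$, Lemma 1.1 gives what we need.

Let $z\in\mathbb Z$. The condition on $\mu=\nu^+$ is $\mu_p\ge q\ge\mu_{p+1}$. Such diagrams correspond bijectively to pairs of strictly decreasing sequences of positive half-integers

$$x_i=\mu_i-i-z+\tfrac12\quad(i\le p),\qquad x'_j=\mu_j'-j+z+\tfrac12\quad(j\le q).$$

In the rectangle $p\times q$, the hook lengths are $x_i+x_j'$, and the content factors give a constant. By the hook-content formula, the parts of $\mu$ to the right of the rectangle and below it contribute constant multiples of $V(x)^2$ and $V(x')^2$. Thus

$$m^*_z(\mu)=\text{const}\cdot\frac{V(x)^2V(x')^2}{\prod_{i,j}(x_i+x_j')^2}. \tag{6.4}$$

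This is homogeneous of degree $z^2-p-q$. Summation against $M^{-z^2}m_z^*$ is therefore a Riemann sum for a multiple of $\mathfrak N$ on $\{h^+>0\}$. This proves the convergence.

For (6.3), we may assume $n=\min(p,q)\ge1$, since otherwise (6.4) has no denominator. Rescale the variables by $M$, and pair $x_{p-k}$ with $x'_{q-k}$ for $0\le k<n$. Every factor $x_i+x_j'$ other than these $n$ paired sums can be cancelled against a separate factor of the numerator, using

$$\frac{x_i-x_{p-k}}{x_i+x'_{q-k}}\le1\quad(i<p-k),\qquad \frac{x'_j-x'_{q-k}}{x'_j+x_{p-k}}\le1\quad(j<q-k).$$

The remaining factors of the numerator are bounded on $K$. Also, $h_M^+$ is the smallest paired sum. Hence $(h_M^+)^{1/4}$ times the rescaled expression (6.4) is at most

$$\text{const}\cdot\prod_{k=0}^{n-1}(x_{p-k}+x'_{q-k})^{-2+1/(4n)} .$$

The Riemann sums of this function over bounded sets are bounded. ∎

### (d) Proof of Theorem 6.1

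By Lemma 6.2, a subsequence of $Q_M$ converges weakly to a measure $Q$ of mass $\varphi(\lambda)$. Write

$$Q_M(\nu)=\frac{\operatorname{Dim}(\lambda,\nu)}{\operatorname{Dim}\nu}\cdot\varphi(\nu)\operatorname{Dim}\nu .$$

By (B) and Lemma 6.4, $Q=\varphi_\omega(\lambda)\,\mathbb M_B$ on $\Omega^\circ\cap\{h>0\}$.

By (6.2) and (6.3), for compact $K\subset\Omega^\circ$ we have $\limsup Q_M(K\cap\{h<\varepsilon\})=O(\varepsilon^{1/4})$. So $Q$ does not charge $\Omega^\circ\cap\{h=0\}$, and neither does $\mathbb M_B$. Thus $Q=\varphi_\omega(\lambda)\,\mathbb M_B$ on $\Omega^\circ$. In particular, $Q|_{\Omega^\circ}$ is carried by points of type $(q,\tilde q)$.

By §1(c), the measures attached to $B+k$ and $\lambda+k$ converge to $\tau_*^kQ$ along the same subsequence. If $q+k\ge0$ and $\tilde q-k\ge0$, the preceding argument applies to them. If $q+k<0$, the signatures in $B_M+k$ have at least $M-p$ negative coordinates. Then $\beta_1^-=1$ in the limit, and $\tau_*^kQ(\Omega^\circ)=0$. The case $\tilde q-k<0$ is symmetric.

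Lemma 3.1 now shows that $Q$ is carried by $\Omega^\circ$. Comparing total masses gives (6.1). ∎

For an arbitrary block, choose an integer $k$ with $-q\le k\le\tilde q$, and put $\mathbb M_B=\tau_*^{-k}\mathbb M_{B+k}$. Since $\varphi_{\tau^k\omega}(\lambda+k)=\varphi_\omega(\lambda)$, formula (6.1) remains true.

## 7. The decomposition of $T_{zw}$

### (a) The main theorem

**Theorem 7.1.** *For every $(z,w)\in\mathbb C^2$,*

$$T_{zw}\cong\int_\Omega^\oplus T^\omega\,\mathbb M(d\omega),\qquad\mathbb M=\sum_B\mathbb M_B .$$

*The commutant of $T_{zw}$ is $L^\infty(\Omega,\mathbb M)$, and $T_{zw}$ has a cyclic vector fixed by the diagonal subgroup. The class of $\mathbb M$ is as follows.*

1. *If $z,w\notin\mathbb Z$, it is the class of $(\mathfrak M_{z,\bar z}\otimes\mathfrak M_{w,\bar w})|_{\Omega^\circ}$.*
2. *If $z\in\mathbb Z$ and $w\notin\mathbb Z$, it is the image under $\tau^z$ of the class of*
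$$\Big(\sum_{p\ge0}\operatorname{Leb}_{\Theta(p,p)}\otimes\,\mathfrak M_{w+z,\bar w+z}\Big)\Big|_{\Omega^\circ}.$$
*The case $z\notin\mathbb Z$, $w\in\mathbb Z$ is symmetric.*
3. *If $z,w\in\mathbb Z$, it is the sum, over $p,\tilde p\ge0$ with $p+\tilde p+z+w\ge0$, of the Lebesgue classes on the following sets: the points of type $(p+z,\tilde p+w)$ with $\gamma^\pm=0$ and with exactly $p$ nonzero $\alpha_i^+$ and $\tilde p$ nonzero $\alpha_i^-$.*

*Proof.* The description of the class follows from the definition of $\mathbb M_B$, because $F>0$. Different blocks give mutually singular measures, since the numbers of nonzero $\alpha_i^\pm$ differ. By Proposition 5.1, it suffices to decompose $T(B,\varphi)$ for each block.

*Step 1: an isometry.* By Lemma 6.4, $\mathbb M_B$-almost every $\omega$ is a limit of points $\omega_M(\nu)$ with $\nu\in B_M$. By (B) and the monotonicity of $p$ and $\tilde p$,

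$$\varphi_\omega(\eta)=0\quad\text{if }p(\eta)>p\text{ or }\tilde p(\eta)>\tilde p. \tag{7.1}$$

So $\varphi_\omega$ satisfies (5.3) on $B$, and $T(B,\varphi_\omega)$ is a subrepresentation of $T^\omega$.

This subrepresentation is nonzero. Indeed, choose $\nu\in\mathbb{GT}_M$ with probability $\varphi_\omega(\nu)\operatorname{Dim}\nu$. If $p\ge1$, then $\nu_p/M\to\alpha_p^+>0$ in probability by (A). So $p(\nu)\ge p$ with probability tending to $1$, and the same holds for $\tilde p$. By (7.1), $\nu\in B$ with probability tending to $1$. Since $T^\omega$ is irreducible, $T(B,\varphi_\omega)=T^\omega$.

For $\lambda\in B$, send $A\in\operatorname{End}V_\lambda$ to the section whose value at $\omega$ is $A$, viewed as a vector of $T^\omega$. By (6.1), this defines an isometric intertwiner

$$J:\ T(B,\varphi)\to\int^\oplus T^\omega\,\mathbb M_B(d\omega).$$

Its range contains a countable family of sections that is total in almost every fibre.

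*Step 2: the diagonal operators.* For a bounded continuous function $f$ on $\Omega$, put

$$Z_M(f)=\sum_{\nu\in\mathbb{GT}_M}f(\omega_M(\nu))\,\Pi_\nu,$$

where $\Pi_\nu$ projects onto the $\nu$-isotypic component for $U(M)\times\{1\}$. In any unitary representation, $Z_M(f)$ lies in the von Neumann algebra generated by the group, and $\|Z_M(f)\|\le\sup|f|$. For $A\in\operatorname{End}V_\lambda$, viewed in $T^\omega$,

$$\|Z_M(f)A-f(\omega)A\|^2=\operatorname{tr}AA^*\sum_\nu|f(\omega_M(\nu))-f(\omega)|^2\operatorname{Dim}(\lambda,\nu)\,\varphi_\omega(\nu).$$

Since $\operatorname{Dim}(\lambda,\nu)\le\operatorname{Dim}\nu$, this tends to $0$ by (A) applied to $\chi^\omega$. Thus $Z_M(f)\to f(\omega)$ strongly in $T^\omega$. By dominated convergence, in any direct integral of the $T^\omega$, the operators $Z_M(f)$ converge strongly to multiplication by $f$.

*Step 3: conclusion.* By Step 2, every closed invariant subspace of the direct integral is stable under multiplication by such functions $f$. A section orthogonal to the range of $J$ is therefore orthogonal, almost everywhere, to each section of the total family in Step 1. So it vanishes, and $J$ is onto.

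An operator in the commutant of $T_{zw}$ commutes with the diagonal operators, so it is decomposable. Its fibres are scalars by irreducibility.

Finally, $\mathbb M$ is $\sigma$-finite, so there is a strictly positive $g\in L^2(\mathbb M)$. The section $g(\omega)\xi^\omega$ is fixed by the diagonal subgroup, and it is cyclic by the argument used for $J$. ∎

### (b) Disjointness

**Corollary 7.2.** *The representations $T_{z_1w_1}$ and $T_{z_2w_2}$ are equivalent if $z_2\in\{z_1,\bar z_1\}$ and $w_2\in\{w_1,\bar w_1\}$. Otherwise they are disjoint.*

*Proof.* The class of $\mathbb M$ is unchanged when $z$ or $w$ is conjugated, which gives the first claim. By Step 2 above, an intertwiner commutes with the diagonal operators, so mutually singular measures give disjoint representations. By symmetry, it remains to show that a typical point $\omega$ determines $z$ up to conjugation.

If only finitely many $\alpha_i^+$ are nonzero, then $z$ is an integer. It equals $q-p$, where $p$ is their number and $q$ is read from the type of $\omega$.

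Otherwise $z\notin\mathbb Z$, and $\omega$ determines $r=r(z,\bar z)$ and $\kappa=\kappa(z,\bar z)$ through (1.3) and (4.3). The definitions give $\pi\cot\pi z=r\bar z-\kappa$. If $z_1\ne z_2$ have the same $r$ and $\kappa$, subtracting the two equations gives

$$(z_2-z_1)\sum_{k\in\mathbb Z}\frac1{(k-z_1)(k-z_2)}=r\,(\bar z_1-\bar z_2).$$

So the sum has modulus $r=\sum|k-z_1|^{-2}=\sum|k-z_2|^{-2}$. Equality in the Cauchy–Schwarz inequality forces $z_2=\bar z_1$. ∎

### (c) The hypergeometric process for $\Re(z+w)\le-\frac12$

The process of [BO2] also describes the spectrum in the new range, once finitely many points are added to it.

**Proposition 7.3.** *Let $z,w\notin\mathbb Z$, and let $n\ge0$ be an integer with $\Re(z+w)+n>-\frac12$. The class of $\mathbb M$ is obtained as follows. Take $\omega'$ distributed according to the spectral measure of $\chi_{z+n,\bar z+n,w,\bar w}$. Adjoin to it $n$ new coordinates $\alpha_1^+>\dots>\alpha_n^+>\alpha_1^+(\omega')$, distributed according to Lebesgue measure, keeping $\gamma^+=0$.*

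*Proof.* Let $\hat\mu$ be $\mu$ with its first row removed. Computing the hooks in the first row gives

$$m_{z,z'}(\mu)=\frac{(-z)_{\mu_1}(-z')_{\mu_1}}{(\mu_1!)^2}\prod_{\square\in\hat\mu}\Big(1+\frac1{\mu_1-c(\square)}\Big)^{-2}m_{z+1,z'+1}(\hat\mu).$$

Pass to the vague limit on the set $\{\alpha_1>\alpha_2\}$, which has full measure, using (1.1) and Lemma 1.1. If $\hat\theta$ denotes $\theta$ with $\alpha_1$ deleted, we obtain

$$\mathfrak M_{z,z'}(d\theta)=\frac{\alpha_1^{-z-z'-2}}{\Gamma(-z)\Gamma(-z')}\exp\Big(-2\int\frac{\sigma_{\hat\theta}(ds)}{\alpha_1-s}\Big)\,d\alpha_1\ \mathfrak M_{z+1,z'+1}(d\hat\theta).$$

The density is strictly positive, and the condition defining $\Omega^\circ$ does not involve $\alpha^+$. Iterate $n$ times and apply Theorems 3.2 and 7.1. ∎

By Theorem 4.3, the point $\omega'$ in Proposition 7.3 is an explicit function of a sample of the hypergeometric process.
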